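\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{notation}[thm]{Notation}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
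\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ft}{\mathfrak{t}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divis}{div}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title{Log terminal singularities and iterated test ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize log terminal singularities in a fixed positive characteristic by means of the Frobenius map. Starting from the unit ideal, we take the test ideal repeatedly. We prove that the resulting sequence is stationary if and only if the pair is strongly klt, a condition which agrees with klt as soon as a log resolution exists. Log canonicity and log canonical thresholds are also determined by test ideals. No resolution of singularities is used. For the quotient of a smooth variety by an arbitrary finite group, we obtain a necessary and sufficient criterion involving only the transfer map and Frobenius roots. Given a log resolution, it tells when the motivic integral appearing in the wild McKay correspondence converges.
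\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$ and let $G\subset\GL_d(k)$ be a finite group without pseudo-reflections. Tonini and Yasuda \cite{TY} constructed the moduli space $\Delta_G$ of $G$-torsors over $\Spec k((t))$ and showed that the motivic integral $\int_{\Delta_G}\LL^{d-v}$ is well-defined, provided that the value $\infty$ is allowed. By the wild McKay correspondence \cite{Yas19}, its finiteness is a question about singularities: if the integral is finite, then $\mathbb{A}^d_k/G$ is klt (Kawamata log terminal), and the converse holds if there is a log resolution.

Wild quotients may or may not be klt. Yasuda asked for a criterion \cite[Problems 3.1 and 3.2]{Yas21}. Answers are known for linear actions of cyclic $p$-groups \cite{Yas14,TaY,Tan} and of split metacyclic groups \cite{TvY}, and for permutation actions \cite{Yas24}. They come from counting formal torsors. An example of Yamamoto \cite{Yam} shows that the problem does not reduce to cyclic subgroups.

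The usual tool for proving that a singularity in characteristic $p$ is klt is the test ideal $\tau(X,B)$. If this is the unit ideal, that is, if the pair $(X,B)$ is strongly $F$-regular, then the pair is klt \cite{HW}. The converse holds for reductions of a fixed pair of characteristic zero modulo large primes \cite{Har,Smi,Tak}, but it fails in any fixed characteristic. For instance, $\mathbb{A}^d_k/G$ is not strongly $F$-regular when $p$ divides $|G|$. The aim of this paper is to show that test ideals nevertheless determine log terminality in every fixed characteristic, once the construction is iterated.

Let $X=\Spec R$ be a normal variety and $B$ an effective $\QQ$-divisor. Every ideal $\fa\subset R$ has a test ideal $\tau(X,B,\fa)\subset R$. We define a descending sequence of nonzero ideals by
\[
\tau^0(X,B)=R,\qquad \tau^{n+1}(X,B)=\tau\bigl(X,B,\tau^n(X,B)\bigr).
\]
When $K_X+B$ is $\QQ$-Cartier, we say that $(X,B)$ is \emph{strongly klt} if for every nonzero $g\in R$ the pair $(X,B+\epsilon\divis g)$ is log canonical for some $\epsilon>0$. This implies klt, and it is equivalent to klt if $(X,B)$ has a log resolution. Our main result is as follows.

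\begin{thm}[Theorems \ref{thm:klt} and \ref{thm:type}]\label{thm:main1}
Let $X$ be a normal affine variety over $k$.
\begin{enumerate}
\item If $K_X+B$ is $\QQ$-Cartier, then $(X,B)$ is strongly klt if and only if the sequence $\tau^n(X,B)$ is stationary.
\item The sequence $\tau^n(X,0)$ is stationary if and only if $(X,B)$ is strongly klt for some $B$.
\end{enumerate}
\end{thm}

Thus strong $F$-regularity means that the sequence stops at once, and log terminality means that it stops eventually. We also describe multiplier ideals, log canonicity and log canonical thresholds in terms of test ideals (Theorem \ref{thm:multiplier} and Corollaries \ref{cor:lc} and \ref{cor:lct}). The last two statements concern the usual notions, with no hypothesis on resolution.

For a quotient, the iteration can be carried out on the smooth cover. Let a finite group $G$ act faithfully on a smooth variety $Y=\Spec S$; the action need not be linear. Let $(X,B)$ be the quotient together with its branch divisor, and let $\Tr=\sum_{\sigma\in G}\sigma\colon S\to S^G$ be the transfer. For an ideal $\fb\subset S$ and a power $q$ of $p$, let $\fb^{[1/q]}$ be the smallest ideal $\fc$ with $\fb\subset\fc^{[q]}$.

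\begin{thm}[Theorem \ref{thm:quotient}]\label{thm:main2}
Put $\ft_0=S^G$ and
\[
\ft_{n+1}=\Tr\bigl((\ft_n^{\,q}S)^{[1/q]}\bigr)\qquad(q\gg0).
\]
Then $(X,B)$ is strongly klt if and only if $\ft_{n+1}=\ft_n$ for some $n$.
\end{thm}

The ideal $\ft_1=\Tr(S)$ is the transfer ideal of modular invariant theory. The theorem gives a criterion for the convergence of $\int_{\Delta_G}\LL^{d-v}$ (Corollary \ref{cor:integral}). We also use it to show that a non-linear quotient is klt at the image of a fixed point if the tangent representation is faithful and has strongly klt quotient (Corollary \ref{cor:tangent}).

We now sketch the proof of Theorem \ref{thm:main1}(1). We first show that the sequence is stationary exactly when some nonzero ideal $\fa$ is contained in its own test ideal, and that this forces the pair to be strongly klt. The main task is to construct $\fa$. If a projective log resolution were available, one could look among high powers of an ideal defining it, in the spirit of \cite{Har,Smi,HY}. We instead work at one valuation at a time, using that the forms $\dlog x_1\wedge\dots\wedge\dlog x_d$ are fixed by the Cartier operator. To find a suitable form at a given real valuation, we approximate it by divisorial valuations with control of log discrepancies. This step is modeled on Temkin's K\"ahler seminorm \cite{Tem}. Log discrepancies of real valuations were studied through $p^{-e}$-linear maps by Canton \cite{Can}.

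Our results have the following limits. We do not bound the number of steps, and we do not prove that klt implies strongly klt in the absence of a log resolution. (Resolution in positive characteristic has recently been announced, see \cite{PS} and Remark 2 there; we make no use of it.) For linear actions, Theorem \ref{thm:main2} is a statement of invariant theory rather than a numerical inequality of Reid--Tai type, and it does not address terminal singularities.

\section{Notation, terminology and convention}

We work over an algebraically closed field $k$ of characteristic $p>0$, and $q=p^e$ denotes a power of $p$ with $e\ge0$. Throughout, $X=\Spec R$ is a normal affine variety of dimension $d\ge1$ with function field $K$, and $B$ is an effective $\QQ$-divisor on $X$. A \emph{form} is an element of $\Omega^d_{K/k}$. We fix a nonzero form $\omega$ and put
\[
K_X=\divis\omega,\qquad D=K_X+B.
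\]
We call $(X,B)$ a \emph{log pair} if $D$ is $\QQ$-Cartier. A nonzero element of $R$ is \emph{admissible} if it vanishes on the singular locus of $X$ and on the support of $B$.

A \emph{valuation} means a real valuation trivial on $k$, while \emph{valuation rings} may have any rank. The set of valuations of $K$ carries the topology of pointwise convergence. A valuation $v$ is \emph{over} $X$ if it is non-negative on $R$. In this case we write $v(\fa)$ for its minimum on a nonzero fractional ideal $\fa$. If $mD$ is Cartier, we put $v(D)=v(\cO_X(-mD))/m$. These are continuous functions of $v$.

A valuation is \emph{divisorial} if it equals $\lambda\ord_E$ for a real number $\lambda>0$ and a prime divisor $E$ on a normal model. Equivalently, it is nontrivial and its residue field has transcendence degree one less than the field itself \cite[VI, \S14]{ZS}. Hence the restriction of a divisorial valuation to a subfield is divisorial or trivial, and its extensions to a finite extension field are divisorial. For a form $\eta$ and $v=\lambda\ord_E$, we put
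\[
A_\eta(v)=\lambda(\ord_E\eta+1).
\]
Thus $A_{f\eta}(v)=v(f)+A_\eta(v)$. The \emph{log discrepancy} of a log pair at a divisorial valuation $v$ over $X$ is $A_{X,B}(v)=A_\omega(v)-v(D)$. The pair is \emph{klt} (resp.\ \emph{log canonical}) if all log discrepancies are positive (resp.\ non-negative).

\begin{defn}
For a log pair, let $\cJ_+(X,B)$ be the ideal of elements $f\in R$ with the following property: for every nonzero $g\in R$ there exists $\epsilon>0$ such that
\[
v(f)+A_{X,B}(v)\ge\epsilon v(g)
\]
for all divisorial valuations $v$ over $X$. The pair is \emph{strongly klt} if $\cJ_+(X,B)=R$.
\end{defn}

\begin{rem}\label{rem:resolution}
Every divisorial valuation over $X$ is positive on some nonzero element of $R$. So $\cJ_+(X,B)$ is contained in the multiplier ideal $\cJ(X,B)$, and strongly klt pairs are klt. If $(X,B)$ has a log resolution $X'$, the two ideals coincide. Indeed, for $f\in\cJ(X,B)$ we then have $v(f)+A_{X,B}(v)\ge\epsilon A_{X',0}(v)$ for some $\epsilon>0$ independent of $v$, and log canonical thresholds on the smooth variety $X'$ are positive.
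\end{rem}

For a separating transcendence basis $x=(x_1,\dots,x_d)$ of $K$, we put
\[
\dlog x=\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_d}{x_d}.
\]
Every $f\in K$ is uniquely written as
\begin{equation}\label{eq:expansion}
f=\sum_{\alpha\in\{0,\dots,q-1\}^d}f_\alpha^q\,x^\alpha\qquad(f_\alpha\in K).
\end{equation}
The \emph{Cartier operator} $C$ satisfies $C^e(f\dlog x)=f_0\dlog x$. It is independent of $x$ and preserves regular forms on smooth varieties \cite[\S1.3]{BK}. In particular,
\begin{equation}\label{eq:cartier}
C^e(f^q\eta)=fC^e(\eta),\qquad C^e(\dlog x)=\dlog x.
\end{equation}

\section{Iterated test ideals}

In this section, we recall test ideals in a form suited to our purpose, determine when their iteration stops, and estimate them along divisorial valuations. The material up to the definition of $\tau(\fa)$ is standard \cite{HH,HY,HT,Tak,Sch}; we include the short proofs.

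\begin{lem}\label{lem:cartier}
For a form $\eta$ and a divisorial valuation $v$, we have $A_{C^e\eta}(v)\ge A_\eta(v)/q$.
\end{lem}

\begin{proof}
We may assume $\eta\ne0$ and $v=\ord_E$. Let $t$ be a uniformizer and $n=\lceil A_\eta(v)/q\rceil-1$. Then $t^{-qn}\eta$ is regular along $E$, hence so is $t^{-n}C^e\eta$. Thus $A_{C^e\eta}(v)\ge n+1$.
\end{proof}

By a \emph{map of degree} $q$ we mean an additive map $\phi\colon R\to R$ with $\phi(f^qg)=f\phi(g)$. By duality for the Frobenius morphism, these are exactly the maps
\[
\phi_\theta\colon f\longmapsto C^e(f\theta)/\omega,\qquad \divis\theta\ge qK_X.
\]
We put
\[
\Omega_e=\{\theta\mid\divis\theta\ge qD\}\cup\{0\},\qquad\cC_e=\{\phi_\theta\mid\theta\in\Omega_e\}.
\]
The set $\cC_e$ is stable under multiplication by $R$ on either side. For $\theta\in\Omega_e$ and $\theta'\in\Omega_{e'}$, the composite $\phi_{\theta'}\phi_\theta$ corresponds to $(\theta'/\omega)^q\theta$. This form lies in $\Omega_{e+e'}$ because $B\ge0$. Hence $\cC_{e'}\cC_e\subset\cC_{e+e'}$.

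\begin{defn}
A nonzero $c\in R$ is a \emph{test element} of $(X,B)$ if for every nonzero $g\in R$ there exist $e$ and $\phi\in\cC_e$ with $\phi(g)=c$.
\end{defn}

Nonzero multiples of a test element are test elements. If $R$ is regular and $B=0$, then $1$ is a test element \cite{HH}.

\begin{lem}\label{lem:test-element}
Every admissible element $h$ has a positive power which is a test element.
\end{lem}

\begin{proof}
A map of degree $q$ on the regular ring $R[1/h]$ belongs to $\cC_e$ after multiplication by a power of $h$. So there is $\phi\in\cC_1$ such that $c_1=\phi(1)$ is a positive power of $h$. For the same reason, given $g\neq0$, there are $e$, $M\ge0$ and $\psi\in\cC_e$ with $\psi(g)=c_1^M$. Multiplying by a power of $c_1$ and applying $\phi$, we can replace $M$ with $\lceil M/p\rceil+1$. This is smaller than $M$ when $M\ge4$. Hence $c_1^3$ is a test element.
\end{proof}

For a nonzero $g\in R$ and an ideal $\fa\subset R$, we define an ideal
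\[
\tau_g(\fa)=\sum_{e\ge0}\sum_{\phi\in\cC_e}\phi(g\,\fa^{p^e}).
\]
If $c$ is a test element, then $\tau_c(\fa)\subset\tau_g(\fa)$. Indeed, if $\phi(g)=c$ with $\phi\in\cC_e$, then $\phi'(ca)=\phi'\phi(ga^q)$ for all $\phi'\in\cC_{e'}$ and $a\in\fa^{p^{e'}}$.

\begin{defn}
The \emph{test ideal} of $\fa$ is $\tau(\fa)=\tau(X,B,\fa):=\tau_c(\fa)$, where $c$ is any test element. The \emph{iterated test ideals} $\tau^n=\tau^n(X,B)$ are defined by $\tau^0=R$ and $\tau^{n+1}=\tau(\tau^n)$. We say that $\fa$ is \emph{persistent} if $\fa\subset\tau(\fa)$.
\end{defn}

The operation $\tau$ preserves inclusions and sends nonzero ideals to nonzero ideals. So the $\tau^n$ form a descending sequence of nonzero ideals, each of which contains every persistent ideal. A sum of persistent ideals is persistent, hence there is a largest one. It will be important that $c$ does not depend on $\fa$, and that $c$ may be replaced with any nonzero multiple.

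\begin{prop}\label{prop:stationary}
The sequence $\tau^n$ is stationary if and only if there exists a nonzero persistent ideal. In this case its limit is the largest persistent ideal.
\end{prop}

\begin{proof}
The limit of a stationary sequence is nonzero and persistent. Conversely, suppose that the largest persistent ideal $\fa$ is nonzero. The supports of the modules $\tau^n/\fa$ decrease, so they are equal to a fixed closed subset $Z$ for $n\gg0$. We have to show that $Z$ is empty.

Suppose that $\fp$ is a generic point of $Z$. The modules $(\tau^n/\fa)_\fp$ have finite nonzero length for $n\gg0$. Hence, for some large $n$, the ideal $\fc=\tau^n$ satisfies $\fc_\fp=\tau(\fc)_\fp\ne\fa_\fp$. Choose $r\in R\setminus\fp$ with $r\fc\subset\tau(\fc)$.

Take a test element $c$ and a nonzero $g\in\fa$. Since $cg$ is a test element and $R$ is Noetherian, there is an integer $N\ge1$ such that
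\[
\tau(\fc)=\sum_{p^e\le N}\sum_{\phi\in\cC_e}\phi(cg\,\fc^{p^e}).
\]
Put $\fa'=\fa+r^N\fc$. For $q\le N$ we have $N(q-1)\le(N-1)q$, and therefore
\[
(\fa')^q\supset g\,r^{N(q-1)}\fc^{q-1}\supset g\,r^{(N-1)q}\fc^q.
\]
It follows that $\tau(\fa')\supset r^{N-1}\tau(\fc)\supset r^N\fc$. We also have $\tau(\fa')\supset\tau(\fa)\supset\fa$. Thus $\fa'$ is persistent and $r^N\fc\subset\fa$. This contradicts $\fc_\fp\ne\fa_\fp$.
\end{proof}

\begin{lem}\label{lem:estimate}
Let $(X,B)$ be a log pair, $\fa$ a nonzero ideal and $0\ne g\in R$. There exists $N$ with the following property: for every divisorial valuation $v$ over $X$ there is $q\le N$ such that
\[
v(\tau(\fa))+A_{X,B}(v)\ge v(\fa)+\frac{v(g)+A_{X,B}(v)}{q}.
\]
\end{lem}

\begin{proof}
Let $c$ be a test element. For some $N$, the ideal $\tau(\fa)$ is generated by elements $f=C^e(cga\theta)/\omega$ with $q\le N$, $a\in\fa^q$ and $\theta\in\Omega_e$. We have $\divis(\theta/\omega)\ge(q-1)D$ and both sides are $\QQ$-Cartier. Hence $A_\theta(v)\ge q\,v(D)+A_{X,B}(v)$. By Lemma \ref{lem:cartier},
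\[
v(f)+A_{X,B}(v)+v(D)=A_{f\omega}(v)\ge v(\fa)+v(D)+\frac{v(g)+A_{X,B}(v)}{q}.
\]
It remains to choose a generator with $v(f)=v(\tau(\fa))$.
\end{proof}

\begin{cor}\label{cor:growth}
Let $(X,B)$ be a log pair. If $v=\ord_E$ is over $X$ and $A_{X,B}(v)\le0$, then $v(\tau^n)\ge n$ for all $n$.
\end{cor}

\begin{proof}
Taking $g$ with $v(g)>0$ in Lemma \ref{lem:estimate}, we get $v(\tau(\fa))>v(\fa)$ for every nonzero ideal $\fa$.
\end{proof}

\section{Approximation by divisorial valuations}

For an arbitrary valuation $u$ and a nonzero form $\eta$, the number $\sup_x u(\eta/\dlog x)$ is a substitute for $A_\eta(u)$. It is essentially the K\"ahler seminorm of \cite{Tem}, written additively. The goal of this section is to compare it with log discrepancies of nearby divisorial valuations without using local uniformization.

\begin{lem}\label{lem:density}
Let $u$ be a valuation over $X$ and let $t\in K^\times$ satisfy $u(t)>0$. Every neighborhood of $u$ contains a divisorial valuation $w$ over $X$ with $w(t)=u(t)$.
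\end{lem}

\begin{proof}
Let $\Sigma\subset K^\times$ be finite and let $n\ge1$. For $f\in\Sigma$, choose an integer $m_f$ with $|nu(f)/u(t)-m_f|<1$. The elements
\[
t,\qquad f^nt^{1-m_f},\qquad f^{-n}t^{1+m_f}\qquad(f\in\Sigma)
\]
have positive values under $u$. So they generate a proper nonzero ideal in the $R$-algebra which they generate. The normalized blowup of this ideal has a prime divisor along which all of them vanish. Let $w$ be its valuation, scaled so that $w(t)=u(t)$. Then $|w(f)-u(f)|<2u(t)/n$ for $f\in\Sigma$.
\end{proof}

\begin{notation}
Let $x$ be a separating transcendence basis of $K$. We put $\delta_i=x_i\,\partial/\partial x_i$. Since $K$ is \'etale over $k(x)$, there is a unique homomorphism of $k$-algebras
\[
T\colon K\longrightarrow K[[z]]=K[[z_1,\dots,z_d]]
\]
with $T(x_i)=x_i(1+z_i)$ and $T(f)\equiv f$ modulo $(z)$. We have
\begin{equation}\label{eq:derivation}
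T(\delta_if)=(1+z_i)\frac{\partial}{\partial z_i}T(f),
\end{equation}
since both sides are derivations in $f$ and agree on the $x_j$. For a valuation $w$ of $K$ and $\rho>0$, we put
\[
w_\rho\Bigl(\sum c_\beta z^\beta\Bigr)=\inf_\beta\bigl(w(c_\beta)+\rho|\beta|\bigr).
\]
Note that
\begin{equation}\label{eq:gain}
w_{2\rho}(F)\ge w_\rho(F)+N\rho\qquad\text{for }F\in(z)^N.
\end{equation}
\end{notation}

\begin{lem}\label{lem:taylor}
Let $u$ be a valuation and $\epsilon>0$. Suppose that $u(\delta_if)\ge u(f)-\epsilon$ for all $i$ and $f\in K$. Put $r=dp\epsilon$. Then $u_r(Tf)\ge u(f)$ for all $f\in K$.
\end{lem}

\begin{proof}
We claim that the terms of \eqref{eq:expansion} satisfy
\[
u(f_\alpha^qx^\alpha)\ge u(f)-d(q-1)\epsilon.
\]
For $q=p$, the term of index $\alpha$ is the image of $f$ under $\prod_i\bigl(1-(\delta_i-\alpha_i)^{p-1}\bigr)$, which gives the claim. To pass from $q$ to $pq$, we apply this case to each $f_\alpha$. The total loss is $d(q-1)\epsilon+qd(p-1)\epsilon=d(pq-1)\epsilon$.

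Let $\beta\ne0$ and let $q$ be the smallest power of $p$ greater than $|\beta|$, so that $q\le p|\beta|$. Since $T(f_\alpha^q)\equiv f_\alpha^q$ modulo $(z)^q$, the coefficient of $z^\beta$ in $Tf$ is $\sum_\alpha\binom{\alpha}{\beta}f_\alpha^qx^\alpha$. Its value is at least $u(f)-r|\beta|$.
\end{proof}

The conclusion of the last lemma consists of infinitely many inequalities. The next lemma shows that a weaker form of it holds on an open set of valuations.

\begin{lem}\label{lem:open}
Let $u$ be a valuation and $r>0$. Suppose that $u_r(Tf)\ge u(f)$ for all $f\in K$. Then for each $f\in K^\times$, the inequality
\[
w_{2r}(Tf-f)>w(f)
\]
holds for all valuations $w$ in a neighborhood of $u$.
\end{lem}

\begin{proof}
Choose $P\in k[x][Z]$ such that $P(x,f)=0$ and $b:=(\partial P/\partial Z)(x,f)\ne0$. For $N\ge1$, let $F\in K[z]$ be the part of $Tf$ of degree less than $N$. Write
\[
Q(Z)=b^{-1}P\bigl(Tx,F+Z\bigr)=\sum_jQ_jZ^j\qquad(Q_j\in K[z]).
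\]
The values $u_r(Q_j)$ are bounded below independently of $N$. Moreover $Q_0$ and $Q_1-T(b)/b$ belong to $(z)^N$. From \eqref{eq:gain}, their values under $u_{2r}$ tend to infinity with $N$. Also from \eqref{eq:gain}, we have $u_{2r}(T(b)/b-1)\ge r$ and $u_{2r}(F-f)\ge u(f)+r$. We can therefore fix $N$ so that the following inequalities hold for $w=u$:
\begin{gather*}
w_{2r}(F-f)>w(f),\qquad w_{2r}(Q_0)>w(f),\qquad w_{2r}(Q_1-1)>0,\\
w_{2r}(Q_j)+(j-1)w_{2r}(Q_0)>0\qquad(j\ge2).
\end{gather*}
They involve only finitely many elements of $K$, so they hold for all $w$ near $u$.

Fix such a $w$. The map $\Psi(H)=H-Q(H)$ is a $(z)$-adic contraction of the ideal $(z)\subset K[[z]]$, because $Q_0$ and $Q_1-1$ lie in $(z)$. Its fixed point is $Tf-F$, which is thus the $(z)$-adic limit of $\Psi^n(0)$. By the inequalities for $Q_j$ with $j\ge1$, the map $\Psi$ preserves the condition $w_{2r}(H)\ge w_{2r}(Q_0)$. This condition is $(z)$-adically closed. Hence $w_{2r}(Tf-F)\ge w_{2r}(Q_0)>w(f)$, and the lemma follows.
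\end{proof}

\begin{prop}\label{prop:approx}
Let $u$ be a nontrivial valuation over $X$, $\eta$ a nonzero form and $a\in\RR$. Suppose that $u(\eta/\dlog x)\le a$ for every separating transcendence basis $x$. Then for every $\gamma>0$, every neighborhood of $u$ contains a divisorial valuation $v$ over $X$ with $A_\eta(v)<a+\gamma$.
\end{prop}

\begin{proof}
We may assume that $a=\sup_xu(\eta/\dlog x)$. Fix $t\in K^\times$ with $u(t)>0$. Let $\epsilon$ be a positive rational multiple of $u(t)$, so small that $r=dp\epsilon$ satisfies $3dr<\gamma/2$. Choose $x$ with $u(\eta/\dlog x)>a-\epsilon$.

If $\delta_if\ne0$, then replacing $x_i$ with $f$ gives a separating transcendence basis $x'$ with $\dlog x'=(\delta_if/f)\dlog x$. From $u(\eta/\dlog x')\le a$ we get $u(\delta_if/f)>-\epsilon$. Thus Lemmas \ref{lem:taylor} and \ref{lem:open} apply.

The given neighborhood may be assumed to be defined by the values on a finite set $\Sigma\subset K^\times$. We enlarge $\Sigma$ so that it contains $t$, $\eta/\dlog x$ and generators of the $k$-algebra $R$. By Lemmas \ref{lem:density} and \ref{lem:open}, this neighborhood contains a divisorial valuation $w$ over $X$ such that $w(t)=u(t)$, $w(\eta/\dlog x)<a+\gamma/2$ and
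\begin{equation}\label{eq:unit}
w_{2r}(Tf-f)>w(f)\qquad(f\in\Sigma).
\end{equation}

Let $\cT\subset K[[z]]$ be the ring of series $\sum c_\beta z^\beta$ with $w(c_\beta)+3r|\beta|\to\infty$. By Gauss's lemma, $w_{3r}$ is a valuation on $\cT$. The ring $T^{-1}(\cT)$ contains $k[x]$, $\Sigma$ and hence $R$. So $w_{3r}\circ T$ extends to a valuation $v$ of $K$. By \eqref{eq:unit}, $v$ and $w$ agree on $\Sigma$. In particular, $v$ is nontrivial, is over $X$ and lies in the given neighborhood.

Since $r$ is a rational multiple of $w(t)$, the valuation $w_{3r}$ of $K(z)$ is divisorial. The restriction of $v$ to $k(x)$ is its pullback by $T\colon k(x)\to K(z)$. As $K/k(x)$ is finite and $v$ is nontrivial, $v$ is divisorial.

By \eqref{eq:derivation}, we have $v(\delta_if/f)\ge-3r$ for nonzero $f\in R$, and hence for all $f\in K^\times$. Let $y_1,\dots,y_d$ be local coordinates at a general point of the divisor defining $v$, with $y_1$ an equation of this divisor. Then $A_{\dlog y}(v)=0$ and $\dlog y=\det(\delta_iy_j/y_j)\dlog x$. It follows that $A_{\dlog x}(v)\le3dr$, and
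\[
A_\eta(v)=w(\eta/\dlog x)+A_{\dlog x}(v)<a+\gamma.\qedhere
\]
\end{proof}

\section{The characterization of log terminal pairs}

In this section, $(X,B)$ is a log pair. We first recover $\cJ_+(X,B)$ from test ideals and then deduce the first part of Theorem \ref{thm:main1}.

\begin{thm}\label{thm:multiplier}
Let $h$ be an admissible element. For a nonzero $f\in R$, the following are equivalent:
\begin{enumerate}
\item $f\in\cJ_+(X,B)$;
\item there is $\epsilon>0$ such that $v(f)+A_{X,B}(v)\ge\epsilon v(h)$ for all divisorial valuations $v$ over $X$;
\item there is a nonzero ideal $\fa\subset R$ with $f\fa\subset\tau(\fa)$.
\end{enumerate}
In particular, $\cJ_+(X,B)=\bigcup_{\fa\ne0}\bigl(\tau(X,B,\fa):\fa\bigr)$.
\end{thm}

\begin{proof}
$(1)\Rightarrow(2)$ This holds by definition.

$(3)\Rightarrow(1)$ Let $0\ne g\in R$. We apply Lemma \ref{lem:estimate} to $\fa$ and $fg$ and use $v(f)+v(\fa)\ge v(\tau(\fa))$. For every divisorial $v$ over $X$ we obtain $q\le N$ with
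\[
(q-1)\bigl(v(f)+A_{X,B}(v)\bigr)\ge v(g).
\]
So $v(f)+A_{X,B}(v)\ge v(g)/N$ whenever $v(g)>0$. Varying $g$, we see that $v(f)+A_{X,B}(v)$ is always positive. Hence the inequality holds also when $v(g)=0$.

$(2)\Rightarrow(3)$ By Lemma \ref{lem:test-element}, we may assume that $h$ is a test element, and we denote it by $c$. Let
\[
W=\{s\in K^\times\mid f\omega=C^e(sc\theta)\text{ for some }e\ge0\text{ and }\theta\in\Omega_e\}.
\]
By \eqref{eq:cartier}, for every $\xi=\dlog x$ and every nonzero $\theta\in\Omega_e$, the set $W$ contains
\begin{equation}\label{eq:s}
s=\Bigl(\frac{f\omega}{\xi}\Bigr)^{q}\frac{\xi}{c\theta}.
\end{equation}
We claim that every valuation ring $\cO$ of $K$ containing $R$ meets $W$. There are three cases.

\emph{Case 1: $c$ is a unit in $\cO$.} Since $c$ vanishes on the support of $B$, we have $c^n\omega\in\Omega_0$ for some $n$. Thus $f/c^{n+1}\in W\cap\cO$.

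\emph{Case 2: $c$ is not a unit and the prime ideal $\fq=\bigcap_nc^n\cO$ is nonzero.} Then $\fr=\fq\cap R$ is a nonzero prime ideal not containing $c$. So $X$ is smooth and $B$ is zero near $\fr$. Choose $x_1,\dots,x_d\in R$ with $x_1\in\fr$ such that $dx=dx_1\wedge\dots\wedge dx_d$ generates the canonical sheaf at $\fr$. Write $\omega=g\,dx$. There is $b\in R\setminus\fr$ such that $\theta=bg^p\,dx$ belongs to $\Omega_1$. The element \eqref{eq:s} is then
\[
s=\frac{f^p(x_1\cdots x_d)^{p-1}}{bc}\in\fq\cO_\fq=\fq\subset\cO.
\]

\emph{Case 3: $\bigcap_nc^n\cO=0$.} Then $\fp=\sqrt{c\cO}$ has height one, so $\cO_\fp$ is the ring of a real valuation $u$ over $X$ with $u(c)>0$. There exists $\xi=\dlog x$ such that
\begin{equation}\label{eq:positive}
u(f\omega/\xi)>u(D).
\end{equation}
Otherwise we could apply Proposition \ref{prop:approx} to $\eta=f\omega$ and $a=u(D)$. For every $\gamma>0$, it would give a divisorial valuation $v$ over $X$ with $v(c)>u(c)/2$ and
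\[
v(f)+A_{X,B}(v)=A_{f\omega}(v)-v(D)<2\gamma,
\]
contrary to (2).

Let $mD$ be Cartier. Choose $g\in K^\times$ with $\divis g\ge mD$ and $u(g)=m\,u(D)$. Choose $b\in K^\times$ with $\divis(b\omega)\ge jD$ for $0\le j<m$. Then $\theta=bg^{\lfloor q/m\rfloor}\omega$ belongs to $\Omega_e$, and the element \eqref{eq:s} satisfies
\[
u(s)=q\bigl(u(f\omega/\xi)-u(D)\bigr)+O(1)\qquad(q\to\infty).
\]
By \eqref{eq:positive}, we have $s\in\fp\cO_\fp=\fp\subset\cO$ for large $q$. This proves the claim.

It follows that the elements $s^{-1}$, $s\in W$, generate the unit ideal of the ring $R[s^{-1}\mid s\in W]$. Indeed, if not, they would all lie in the maximal ideal of a valuation ring containing this ring. Thus there are $s_1,\dots,s_n\in W$, an integer $N\ge1$ and a relation
\[
1=\sum_{\alpha\in\{0,\dots,N\}^n\setminus\{0\}}r_\alpha s_1^{-\alpha_1}\cdots s_n^{-\alpha_n}\qquad(r_\alpha\in R).
\]
Choose a nonzero $a_0\in R$ such that all the elements
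\[
a_\beta=a_0s_1^{\beta_1}\cdots s_n^{\beta_n}\qquad(\beta\in\{0,\dots,N\}^n)
\]
belong to $R$, and let $\fa$ be the ideal they generate. By the relation, the generator $a_{(N,\dots,N)}$ is redundant. For any other generator $a=a_\beta$, there is $i$ with $\beta_i<N$, so that $s_ia\in\fa$. Write $f\omega=C^e(s_ic\theta)$ with $\theta\in\Omega_e$. Then
\[
fa=\phi_\theta\bigl(c\cdot a^{q-1}\cdot s_ia\bigr)\in\phi_\theta(c\,\fa^q)\subset\tau(\fa).
\]
Therefore $f\fa\subset\tau(\fa)$.
\end{proof}

\begin{thm}\label{thm:klt}
For a log pair $(X,B)$, the following are equivalent:
\begin{enumerate}
\item $(X,B)$ is strongly klt;
\item there exists a nonzero persistent ideal;
\item the sequence $\tau^n(X,B)$ is stationary.
\end{enumerate}
If $(X,B)$ has a log resolution, they are also equivalent to $(X,B)$ being klt.
\end{thm}

\begin{proof}
This follows from Theorem \ref{thm:multiplier} with $f=1$, Proposition \ref{prop:stationary} and Remark \ref{rem:resolution}.
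\end{proof}

\begin{cor}\label{cor:lc}
Let $h$ be admissible and put $B_n=B+(1-1/n)\divis h$. The pair $(X,B)$ is log canonical if and only if for every $n\ge1$ there is a nonzero ideal $\fa$ with $h\fa\subset\tau(X,B_n,\fa)$.
\end{cor}

\begin{proof}
The element $h$ is admissible for $(X,B_n)$, and
\[
v(h)+A_{X,B_n}(v)=A_{X,B}(v)+v(h)/n.
\]
If $(X,B)$ is log canonical, then $f=h$ satisfies condition (2) of Theorem \ref{thm:multiplier} for $(X,B_n)$. Conversely, if this condition holds for every $n$, we get $A_{X,B}(v)\ge0$ by letting $n\to\infty$.
\end{proof}

\begin{cor}\label{cor:lct}
Suppose that $(X,B)$ is strongly klt, for instance that $X$ is smooth and $B=0$. Let $0\ne f\in R$ and $t\in\QQ_{\ge0}$. The sequence $\tau^n(X,B+t\divis f)$ is stationary if and only if $t$ is less than the log canonical threshold $\lct(X,B;f)$.
\end{cor}

\begin{proof}
If $(X,B+t\divis f)$ is strongly klt, then taking $g=f$ in the definition shows that $t<\lct(X,B;f)$. If $t<t'\le\lct(X,B;f)$, then
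\[
A_{X,B}(v)-tv(f)\ge(1-t/t')A_{X,B}(v),
\]
so $(X,B+t\divis f)$ is strongly klt. We conclude by Theorem \ref{thm:klt}.
\end{proof}

\section{Varieties without a given boundary}

Test ideals are defined whether or not $K_X$ is $\QQ$-Cartier. Schwede and Smith \cite{SS} proved that a strongly $F$-regular affine variety admits a boundary making it klt. In this section, we weaken their hypothesis to one which is also necessary. As in their proof, the boundary is obtained from a single map of degree $q$.

\begin{thm}\label{thm:type}
The sequence $\tau^n(X,0)$ is stationary if and only if there exists an effective $\QQ$-divisor $B$ such that $(X,B)$ is a strongly klt log pair.
\end{thm}

\begin{proof}
Using a common test element, we see that $\tau(X,B,\fa)\subset\tau(X,0,\fa)$. The ``if'' part thus follows from Theorem \ref{thm:klt} and Proposition \ref{prop:stationary}.

For the converse, let $\fa\ne0$ be persistent for $(X,0)$. Since $X$ is affine, we can choose $\omega$ so that $B_0=-K_X$ is effective. Then $(X,B_0)$ is a log pair with $A_{X,B_0}=A_\omega$. Let $c$ be a test element of $(X,0)$ which lies in $\tau(X,B_0,R)$. By Theorem \ref{thm:multiplier}, we have $c\in\cJ_+(X,B_0)$. There are finitely many maps $\phi_1,\dots,\phi_n$ of degrees $q_1,\dots,q_n$ such that
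\[
\fa\subset\sum_i\phi_i(c^3\fa^{q_i}).
\]

We first make the degrees equal. In each degree $q$ there is a map $\sigma$ with $\sigma(1)=c$. Indeed, take a nonzero $g\in R$ not dividing $c$ and a map $\phi$ with $\phi(g^q)=c$. Its degree $q^*$ must exceed $q$, and we can put $\sigma(f)=\phi(g^qf^{q^*/q})$. Now let $q=\max q_i$, choose $\sigma_i$ of degree $q/q_i$ with $\sigma_i(1)=c$, and put $\phi'_i=\phi_i\sigma_i$. Since $\phi_i(c^3a)=\phi'_i((c^2a)^{q/q_i})$, we get
\[
\fa\subset\sum_i\phi'_i(c^2\fa^q).
\]

Next we merge these maps. Choose $y_1,\dots,y_n\in R$ which are linearly independent over $K^{p^e}$ for some $e\ge1$. Clearing denominators in a dual family, we find a nonzero $g\in R$ and maps of degree $p^e$ such that the $i$-th one sends $y_i$ to $g$ and the other $y_j$ to zero. Composing them with a map sending $g$ to $c$, we obtain maps $\rho_i$ of a common degree $q'>1$ with $\rho_i(y_i)=c$ and $\rho_i(y_j)=0$ for $j\ne i$. The map $\psi=\sum_i\phi'_i\rho_i$ has degree $Q=qq'$ and satisfies $\psi(y_i(ca)^{q'})=\phi'_i(c^2a)$. Hence
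\[
\fa\subset\psi(c\,\fa^Q).
\]

Write $\psi=\phi_{b\omega}$ with $b\in K^\times$ and $\divis b\ge(Q-1)K_X$. By Lemma \ref{lem:cartier}, every divisorial valuation $v$ over $X$ satisfies
\[
v(\fa)+A_\omega(v)\ge v(\fa)+\frac{v(c)+v(b)+A_\omega(v)}{Q}.
\]
Put $B=\frac1Q\divis b-K_X$. Then $B\ge B_0/Q\ge0$, the divisor $K_X+B$ is $\QQ$-Cartier, and
\[
A_{X,B}(v)=A_\omega(v)-\frac{v(b)}{Q}\ge\frac{v(c)+A_{X,B_0}(v)}{Q}.
\]
Since $c\in\cJ_+(X,B_0)$, the pair $(X,B)$ is strongly klt.
\end{proof}

\section{Wild quotient singularities}

In this section, we apply the preceding results to quotients. Let a finite group $G$ act faithfully on a smooth affine variety $Y=\Spec S$. Put $R=S^G$ and let $\pi\colon Y\to X=\Spec R$ be the quotient map. Let $B$ be the effective $\QQ$-divisor such that $\pi^*B$ is the ramification divisor. Then $\pi^*(K_X+B)=K_Y$, so $(X,B)$ is a log pair. If the action is free in codimension one, then $B=0$.

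For an ideal $\fb\subset S$, the ideals $(\fb^q)^{[1/q]}$ increase with $q$ and are equal to $\tau_Y(\fb):=\tau(Y,0,\fb)$ for $q\gg0$ \cite{BMS}. If $S=k[x_1,\dots,x_d]$, then $\fb^{[1/q]}$ is generated by the coefficients $f_\alpha$ in \eqref{eq:expansion}, where $f$ runs over generators of $\fb$.

The following lemma is an instance of the transformation rule of Schwede and Tucker \cite{ST}.

\begin{lem}\label{lem:trace}
For every ideal $\fa\subset R$, we have $\tau(X,B,\fa)=\Tr(\tau_Y(\fa S))$.
\end{lem}

\begin{proof}
We identify forms on $X$ with $G$-invariant rational forms on $Y$. The Cartier operator commutes with $G$ and hence with $\Tr$. Let $\Omega_e^Y$ be the $S$-module of rational forms $\theta$ on $Y$ with $\divis_Y\theta\ge q\divis_Y\omega=q\pi^*D$. Every nonzero $g\in R$ is a test element of $(Y,0)$, so
\[
\Tr(\tau_Y(\fa S))\,\omega=\sum_eC^e\bigl(g\,\fa^{p^e}\Tr(\Omega^Y_e)\bigr).
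\]
An invariant form $\theta$ satisfies $\divis_Y\theta=\pi^*(\divis_X\theta+B)$. Hence $\Omega_e\subset\Omega^Y_e$, and $g_1\Tr(\Omega_e^Y)\subset\Omega_e$ for any nonzero $g_1\in R$ with $\divis g_1\ge B$. The first inclusion gives $g_2\Omega_e\subset\Tr(\Omega^Y_e)$ for any nonzero $g_2\in\Tr(S)$. Let $c$ be a test element of $(X,B)$. Taking $g=cg_1$ and $g=c$ in turn, we obtain
\[
\tau_{cg_2}(\fa)\subset\Tr(\tau_Y(\fa S))\subset\tau_c(\fa).
\]
Both ends are equal to $\tau(X,B,\fa)$.
\end{proof}

\begin{thm}\label{thm:quotient}
Put $\ft_0=R$ and $\ft_{n+1}=\Tr(\tau_Y(\ft_nS))$. The following are equivalent:
\begin{enumerate}
\item $(X,B)$ is strongly klt;
\item $\ft_{n+1}=\ft_n$ for some $n$;
\item there exist a nonzero ideal $\fa\subset R$ and $q$ such that $\fa\subset\Tr\bigl((\fa^qS)^{[1/q]}\bigr)$.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma \ref{lem:trace}, we have $\ft_n=\tau^n(X,B)$, and (3) says that there is a nonzero persistent ideal. We conclude by Theorem \ref{thm:klt}.
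\end{proof}

In the next statement, $v$ is the function on $\Delta_G$ associated with the representation, as in \cite{TY}.

\begin{cor}\label{cor:integral}
Let $G\subset\GL_d(k)$ be a finite group without pseudo-reflections, and suppose that $\mathbb{A}^d_k/G$ has a log resolution. Then $\int_{\Delta_G}\LL^{d-v}\ne\infty$ if and only if the sequence $\ft_n$ is stationary.
\end{cor}

\begin{proof}
Under these assumptions, the integral is finite if and only if $\mathbb{A}^d_k/G$ is klt (\cite[Corollary 1.4]{Yas19}; see also \cite[\S2]{Yas21}). We apply Remark \ref{rem:resolution} and Theorem \ref{thm:quotient}.
\end{proof}

\begin{example}
Let a generator $\sigma$ of $G=\ZZ/p\ZZ$ act on
\[
S=k[x_1,\dots,x_d]\Bigl[\prod_i(1-x_i^{p-1})^{-1}\Bigr]
\]
by $x_i\mapsto x_i/(1+x_i)$. Put $\fm=(x_1,\dots,x_d)$. The operator $\sigma-1$ raises the $\fm$-adic order and $\Tr=(\sigma-1)^{p-1}$, so $\Tr(\fm^j)\subset\fm^{j+p-1}$. We have $\Tr(1)=0$ and $\Tr(x_i)=-x_i^p/(1-x_i^{p-1})$. Therefore
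\[
\ft_1=\Tr(\fm),\qquad\fm^{[p]}\subset\ft_1S\subset\fm^p.
\]
Recall that $\tau_Y(\fb)$ depends only on the integral closure of $\fb$, and that $\tau_Y(\fm^j)=\fm^{\max(j-d+1,0)}$ \cite{HY}. If $d\ge p$, then $\tau_Y(\ft_1S)\supset\fm$ and $\ft_2=\ft_1$. If $d<p$, then $\ft_n\subset\fm^j$ with $j\ge p$ implies $\ft_{n+1}\subset\fm^{j+p-d}$, so the sequence is not stationary. Thus $(X,B)$ is strongly klt exactly when $d\ge p$, although it is never strongly $F$-regular.
\end{example}

A wild action is in general not linearizable near a fixed point. The ideals $\ft_n$ still allow us to compare it with its linear part.

\begin{cor}\label{cor:tangent}
Let $y\in Y$ be a closed point fixed by $G$. Suppose that $G$ acts faithfully on $V=T_yY$ and that the quotient pair of $V$ is strongly klt. Then $(X,B)$ is klt at $\pi(y)$, that is, $A_{X,B}(v)>0$ for every divisorial valuation $v$ over $X$ whose center contains $\pi(y)$.
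\end{cor}

\begin{proof}
Let $\fm$ be the maximal ideal of $y$, so that $\mathrm{gr}_\fm S=k[V]$. For a subspace $I\subset S$, let $\ini(I)\subset k[V]$ be the span of the initial forms of its elements. We need two inclusions.

First, the transfer of the initial form of $f$ is either zero or the initial form of $\Tr f$. Hence $\Tr(\ini I)\subset\ini(\Tr I)$.

Second, $(\ini\fb)^{[1/q]}\subset\ini(\fb^{[1/q]})$ for an ideal $\fb\subset S$. Indeed, expand $f\in\fb$ as $\sum f_\alpha^qx^\alpha$ in the completion $\hat S=k[[x_1,\dots,x_d]]$. Each $f_\alpha$ belongs to $\fb^{[1/q]}\hat S$, and the initial form of $f$ is the sum of some of the terms $\ini(f_\alpha)^qx^\alpha$.

Let $\ft_n(V)\subset k[V]^G$ be the homogeneous ideals associated with the action on $V$. By induction, the two inclusions give $\ft_n(V)\subset\ini(\ft_n)$ for all $n$. The sequence $\ft_n(V)$ is stationary by Theorem \ref{thm:quotient}. So there is a fixed $q$ such that each $\ft_n$ contains an element $f_n\notin\fm^q$.

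Let $v=\ord_E$ have center containing $\pi(y)$, and extend it to a divisorial valuation of $k(Y)$. Its center on $Y$ contains $y$. Since $f_n\notin\fm^{[q]}$, there is a form $\theta$, regular at $y$, such that $C^e(f_n\theta)$ does not vanish at $y$. By Lemma \ref{lem:cartier},
\[
A_{Y,0}(v)=A_{C^e(f_n\theta)}(v)\ge\frac{v(f_n)+A_{Y,0}(v)}{q}.
\]
Thus $v(\ft_n)\le(q-1)A_{Y,0}(v)$ for all $n$. From Corollary \ref{cor:growth}, we conclude that $A_{X,B}(v)>0$.
\end{proof}

\end{document}
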